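\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\co}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\bM}{\mathbf M}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Ind}{\mathrm{Ind}}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\renewcommand{\labelenumi}{(\alph{enumi})}

\begin{document}

\title{Central values of level one eigenforms over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field of any degree $d$ whose normal closure has Galois group $S_d$, and whose discriminant is not $2$ or $5$ times a square. We show that the number of level one eigenforms of weight $k\equiv 0\pmod 4$ whose base change to $F$ has vanishing central $L$-value is bounded independently of $k$. For a wider class of totally real fields, the eigenforms with nonzero central value have a positive rational density.
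\end{abstract}

\maketitle

\section{Introduction}

For each prime $p$ fix an embedding of $\Q^\alg\subset\C$ into $\Q_p^\alg$. Let $F$ be a totally real number field, with normal closure $\tilde F$, and let $f$ be an elliptic newform of even weight $k$ and trivial character. By a theorem of Dieulefait \cite{dieulefait}, $f$ has a base change $f_F$, a Hilbert newform over $F$. Thus $L(s,f_F)$ is an entire $L$-function of degree $2[F:\Q]$ with center $s=k/2$. For $k$ divisible by $4$ put
$$
b_F(k)=\#\{\text{normalized eigenforms } f\in S_k(\mathrm{SL}_2(\Z)) : L(k/2,f_F)=0\}.
$$
There are $k/12+O(1)$ eigenforms in all. No root number forces any of these values to vanish, and the philosophy of Katz and Sarnak \cite{KS} predicts that $b_F(k)=o(k)$.

For $F=\Q$, Luo \cite{luo} proved that a positive proportion of the central values are nonzero, and Balkanova and Frolenkov \cite{BF} obtained the proportion $1/5$. Recently Jin \cite{jin} has shown that $b_\Q(k)=0$. Xue \cite{xue} has shown that a fixed quadratic twist of root number $+1$ vanishes for $O(\sqrt k)$ eigenforms, and for none when the discriminant lies in certain explicit families. This gives $b_F(k)=O(\sqrt k)$ when $F$ is a compositum of real quadratic fields. Both papers use forms of half-integral weight modulo $2$, and concern only quadratic twists. We know of no other field $F$ for which even a positive proportion of the values has been shown to be nonzero. The analytic conductor is about $k^{2[F:\Q]}$ while the family has size about $k$, so the method of moments is not available once the degree is large.

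We work with fields of arbitrary degree, under the following hypothesis.
\begin{itemize}
\item[(P)] The character of every irreducible constituent of $\Ind_F^\Q\mathbf 1$ is an integral linear combination of permutation characters of $\Gal(\tilde F/\Q)$.
\end{itemize}
This holds if $\Gal(\tilde F/\Q)$ is doubly transitive on the embeddings of $F$, and also if it is isomorphic to a symmetric group. Set
$$
w(F)=\gcd\{p^2-1 : p\ge5 \text{ splits completely in }F\}.
$$
This is a multiple of $24$. By Chebotarev's theorem it equals $24$ unless $\tilde F$ contains $\sqrt2$, $\cos(2\pi/9)$, or $\cos(2\pi/r)$ for a prime $r\ge5$. Our main result, Theorem \ref{main}, says that \emph{if $F$ satisfies {\rm (P)} and $w(F)=24$, then $b_F(k)$ is bounded}. Without the condition on $w(F)$, the proportion of nonzero central values tends to a rational number which is at least $12/w(F)$. In particular $b_F(k)$ is bounded for every totally real $S_d$-field whose discriminant is not $2$ or $5$ times a square, and for every totally real $A_d$-field with $d\ge5$. Corollaries \ref{artin} and \ref{depth} give consequences for Artin twists and for weight two forms of prime power level.

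The proof has three parts. In \S\ref{sec:cm} we show that, for $p$ split in $F$, nonvanishing of $L(k/2,f_F)$ is an open condition on the $p$-adic Hecke algebra of $\PGL_2$ over $\Q$. The technique of adapting an auxiliary CM extension to a single form, and carrying its nonvanishing through a $p$-adic family by means of CM points, was used for Hida families by Howard \cite{howard}. Our forms are not ordinary, and the necessary multiplicity one statement comes from the $p$-adic Langlands correspondence \cite{paskunas,pan}. (When $F=\Q$, related interpolation results are given by the zeta elements of \cite{CoW,nakamura} and the sign decomposition of \cite{BKNO}.) In \S\ref{sec:two} we construct one form of weight two with nonzero central value over $F$. We kill a Selmer group by raising the level, in the manner of \cite{MR,zhang}, and apply a theorem of Wan \cite{wan}. In \S\ref{sec:one} we remove the primes from the level one at a time, as Khare and Wintenberger \cite{KW} do for modularity. A theorem of Fu \cite{fu} then shows that $\lim b_F(k)/k$ exists and has denominator dividing $p^3-p$ for every split prime $p$. As in Minkowski's bound for finite linear groups, varying $p$ leaves very few possibilities.

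We do not treat all totally real fields. Hypothesis (P) enters only in Lemma \ref{parity}, where it reduces the parity of the Selmer ranks of certain Artin twists to a theorem of Nekov\'a\v r. The method gives no lower bound for the nonzero central values.

Unless stated otherwise, newforms have trivial character. We write $\pi_{f,q}$ for the local component of $f$ at $q$, and normalize the Galois representations of $f$ to have cyclotomic determinant. Implied constants are independent of the weight.

\section{The Hecke algebra}
\label{sec:hecke}

Let $p\ge5$ be prime. Put $G=\PGL_2(\Q_p)$ and $G_0=\PGL_2(\Z_p)$, and let $G_n\subset G_0$ be the kernel of reduction modulo $p^n$. For $k\ge2$ even let $W_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$. Choose a nonsquare $u\in\Z_p^\times$, and let $H=H_p\subset G_0$ be the image of $\Q_p(\sqrt u)^\times$ with respect to the basis $1,\sqrt u$. The group $H$ is procyclic and acts simply transitively on $\mathbb P^1(\Q_p)$. The element $c=\mathrm{diag}(1,-1)$ normalizes $H$ and acts on it by inversion. Put $C_p=HG_1$.

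\begin{Def}
Let $M$ be squarefree and prime to $6p$. Denote by $\cS(M)$ the set of newforms $f$ which are unramified outside $M$ and satisfy $\pi_{f,q}^{C_q}\ne0$ for all $q\mid M$. Denote by $\cS(M,p)$ the set of newforms which are unramified outside $Mp$, satisfy the same condition at all $q\mid M$, and have $\pi_{f,p}^H\neq0$.
\end{Def}

Thus $\cS(M)\subset\cS(Mp)\subset\cS(M,p)$, and $\cS(1)$ is the set of eigenforms of level one. Forms in $\cS(M)$ have level dividing $M^2$. By multiplicity one for toric functionals \cite{tunnell,wald}, the spaces of invariants in the definition are lines. For $f\in\cS(M,p)$ of weight $k$, let $s_p(f)=\pm1$ be the eigenvalue of $c$ on the line $W_k^H\otimes\pi_{f,p}^H$. The line $W_k^H$ is spanned by a power of the norm form, so
\begin{equation}\label{sign}
s_p(f)=(-1)^{k/2-1}\mu(-1)\qquad\text{if }\pi_{f,p}=\Ind(\mu\otimes\mu^{-1}).
\end{equation}
We say that $f$ is \emph{irreducible at $p$} if its $p$-adic Galois representation is absolutely irreducible on a decomposition group at $p$. This holds if $\pi_{f,p}$ is supercuspidal.

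\begin{Lem}\label{hida}
Fix $N$ and $p$. The number of newforms of weight $k$ and level dividing $N$ which are not irreducible at $p$ is $O(1)$.
\end{Lem}

\begin{proof}
Such a form becomes $p$-ordinary after twisting by a Dirichlet character of bounded $p$-power conductor. The number of ordinary eigenforms of bounded level and any character is bounded independently of the weight \cite{hida}.
\end{proof}

Let $\Lambda=\Z_p[[G_0]][1/p]$ and $\Lambda_n=\Z_p[[G_n]][1/p]$. The ring $\Lambda_1$ is a noetherian domain, and the words \emph{rank} and \emph{torsion} will refer to it. Let $\Gamma\subset\PGL_2(\Z)$ be the group of elements lying in $C_q$ for all $q\mid M$, and put
$$
\bM=H_1(\Gamma,\Lambda)=\Q_p\otimes\varprojlim_n H_1(\Gamma,\Z_p[G_0/G_n]).
$$
This is the completed homology of $\PGL_2$ with tame level $\prod_{q\mid M}C_q$. The group $\Gamma$ has a free normal subgroup of finite index, so $\bM$ is a direct summand of the kernel of a map $\Lambda^a\to\Lambda$. Hence $\bM$ is finitely generated and torsion free. Let $\T\subset\mathrm{End}_\Lambda(\bM)$ be the compact $\Z_p$-algebra topologically generated by the Hecke operators $T_r$ for primes $r\nmid Mp$.

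The module $H_0(\Gamma,\Lambda)$ is finite dimensional and smooth. The Lie algebra homology of $\mathfrak{sl}_2$ with finite dimensional coefficients vanishes in degrees $1$ and $2$. The Hochschild-Serre spectral sequence therefore gives Hecke equivariant isomorphisms
\begin{equation}\label{control}
\bM\otimes_{\Lambda_n}W_k\cong H_1(\Gamma,\Q_p[G_0/G_n]\otimes W_k).
\end{equation}
By Eichler-Shimura theory, a form $f\in\cS(M,p)$ of weight $k$ occurs on the right with multiplicity $\dim\pi_{f,p}^{G_n}$. It therefore defines a continuous homomorphism
$$
x_f:\T\to\Q_p^\alg,\qquad x_f(T_r)=r^{1-k/2}a_r(f).
$$
For an ideal $I\subset\T$ define
$$
\nu(I)=\frac{\mathrm{rank}(\bM/I\bM)}{p^3-p}.
$$
The use of such ranks to count automorphic forms goes back to Calegari and Emerton \cite{CE}.

\begin{Lem}\label{count}
The number of $f\in\cS(M)$ of weight $k$ with $x_f(I)=0$ is $\nu(I)k+O(1)$. If $x_f(I)\ne0$ for some $f\in\cS(M,p)$, then $\nu(I)<\nu(0)$.
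\end{Lem}

\begin{proof}
Take $n=0$ in (\ref{control}). The Eisenstein part has bounded dimension, and the cuspidal part contains each weight $k$ member of $\cS(M)$ exactly once. So the number in question is $\dim X\otimes_\Lambda W_k+O(1)$, where $X=\bM/I\bM$.

Put $m=[G_0:G_1]=p^3-p$ and $a=\mathrm{rank}\,X$. As $G_0$ has no nontrivial finite normal subgroup, $\F_p[[G_0]]$ is a prime ring \cite[Theorem A]{AB}, and hence so is $\Lambda$. The artinian ring obtained from $\Lambda$ by inverting the nonzero elements of $\Lambda_1$ is therefore simple. The modules $X^m$ and $\Lambda^a$ have the same rank, so they become isomorphic over this ring. Thus there is an injection $\Lambda^a\to X^m$ with torsion cokernel $Y$.

Fu \cite[Theorem 1.4]{fu} proves that $\dim H_i(G_1,Y\otimes W_k)=O(1)$ for every $i$ and every finitely generated torsion module $Y$. The same bound then holds for $G_0$. It follows that $m\dim X\otimes_\Lambda W_k=a(k-1)+O(1)$, which proves the first claim.

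If $x_f(I)\neq0$ then $I\bM\ne0$. Since $\bM$ is torsion free, $I\bM$ has positive rank.
\end{proof}

\section{Results over CM fields}
\label{sec:cm}

For a representation $\pi$ of $G$ and $s=\pm1$ write
$$
\pi^s=\{v\in\pi^H: cv=sv\}.
$$
We begin by bounding these spaces. The restriction of mod $p$ and $p$-adic representations of $G$ to tori has been studied by Morra \cite{morra} and by Chen and Wang \cite{CW}. We need to keep track of the action of $c$, so we give direct proofs. Let $\F$ be a sufficiently large finite field of characteristic $p$. For a smooth character $\delta:\Q_p^\times\to\F^\times$ let $I(\delta)$ be the unnormalized parabolic induction of $\delta\otimes\delta^{-1}$.

\begin{Lem}\label{modp}
\begin{enumerate}
\item $I(\delta)^s$ has dimension $1$ if $s=\delta(-1)$, and is zero otherwise.
\item If $\pi$ is absolutely irreducible and supersingular, then $\dim\pi^s\le1$.
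\item If $\pi$ is any absolutely irreducible smooth $\F$-representation of $G$, then $\pi^H$ is finite dimensional.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) holds because $H$ is simply transitive on $\mathbb P^1(\Q_p)$ and $c$ is diagonal. By \cite{BL}, a representation as in (c) is supersingular, a character, an $I(\delta)$, or the quotient of an $I(\delta)$ by a character. So (c) follows from (a) and (b).

For (b), recall from \cite{BL,breuil} that there is an exact sequence
$$
0\to\mathcal I\xrightarrow{T}\mathcal I\to\pi\to0,
$$
where $\mathcal I$ is compactly induced from an irreducible representation $\sigma$ of $\PGL_2(\F_p)$. Write $\mathcal I=\bigoplus_x\sigma_x$, the sum being over the vertices of the tree of $G$. For adjacent vertices $x,y$ let $U_{xy}$ be the unipotent subgroup fixing $y$ in the copy of $\PGL_2(\F_p)$ which acts on $\sigma_x$. The operator $T$ is the sum of maps
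$$
\sigma_x\twoheadrightarrow(\sigma_x)_{U_{xy}}\cong\sigma_y^{U_{yx}}\hookrightarrow\sigma_y.
$$
If $U\neq U'$ are two unipotent subgroups of order $p$, then $\sigma^U\to\sigma_{U'}$ is an isomorphism of lines. The map $\sigma^U\to\sigma_U$ is zero unless $\dim\sigma=1$.

Let $x_0,x_1,\dots$ be a ray fixed by $c$ and starting at the vertex fixed by $H$. The group $H$ is transitive on each sphere about $x_0$. For $n\ge1$ the stabilizer $H(n)$ of $x_n$ acts on $\sigma_{x_n}$ through $U_{x_nx_{n-1}}$. Hence $\mathcal I^H=\bigoplus A_n$ and $\mathcal I_H=\bigoplus B_n$, where $A_n$ and $B_n$ are the invariants and coinvariants of $H(n)$ on $\sigma_{x_n}$. They are lines for $n\ge1$. Write $T=T^++T^-$, where $T^+$ increases the distance from $x_0$ and $T^-$ decreases it.

For $n\ge1$, the maps $T^+:A_n\to A_{n+1}$ and $T^-:B_{n+1}\to B_n$ are isomorphisms, by the facts just recalled. For $n=0$ they are respectively injective and surjective, because $\sigma$ is irreducible and $H$ is transitive on the neighbors of $x_0$. Moreover $T^+$ vanishes on $B_n$ for $n\ge1$. If $\dim\sigma>1$ this is the vanishing of $\sigma^U\to\sigma_U$, and if $\dim\sigma=1$ it is a sum of $p$ equal terms.

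Consequently, for $m\ge1$, $T$ maps $\bigoplus_{n\le m}A_n$ injectively into $\bigoplus_{n\le m+1}A_n$, and maps $\bigoplus_{n\le m+1}B_n$ onto $\bigoplus_{n\le m}B_n$. So the outer terms of the exact sequence
$$
0\to\mathcal I^H/T\mathcal I^H\to\pi^H\xrightarrow{\partial}\ker(T\mid\mathcal I_H)
$$
have dimension at most one. Here $\partial$ comes from the snake lemma applied to $\gamma-1$, with $\gamma$ a topological generator of $H$.

The diagonal torus acts on $\sigma^U$ and $\sigma_U$ by inverse characters, so $c$ acts on $A_1$ and $B_1$ by the same sign. Using $T^\pm$ we see that it acts by this sign on every $A_n$ and $B_n$. On the other hand $(\gamma-1)c=-c\gamma^{-1}(\gamma-1)$, so $\partial c=-c\partial$. Each sign therefore occurs at most once in $\pi^H$.
\end{proof}

\begin{Lem}\label{banach}
Let $\Pi$ be an absolutely irreducible, non-ordinary, admissible unitary Banach representation of $G$ over a finite extension of $\Q_p$. Then $\dim\Pi^s\le1$.
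\end{Lem}

\begin{proof}
We may enlarge the coefficient field. If $\overline\Pi$ is the reduction of an open bounded invariant lattice, then $\dim\Pi^s\le\dim\overline\Pi^s$. By \cite[Theorem 1.1]{paskunas}, $\overline\Pi$ is either absolutely irreducible and supersingular, or has the same semisimplification as $I(\delta)\oplus I(\delta^{-1}\omega)$ for some $\delta$. Here $\omega$ is the mod $p$ cyclotomic character. As $\omega(-1)=-1$, Lemma \ref{modp} gives the result unless one of these two inductions is reducible.

In that case we may assume that $\delta^2=1$. The constituents of $\overline\Pi$ are then $\chi=\delta\circ\det$, $\mathrm{St}\otimes\chi$, and $I(\delta\omega)$, each occurring once. We may choose the lattice so that $\overline\Pi$ has socle $\chi$. Indeed, take its dual to be the image of a nonzero map from the projective envelope of $\chi^\vee$ to the dual of $\Pi$; see \cite[\S4]{paskunas}. By \cite[\S10.1]{paskunas},
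$$
\mathrm{Ext}^1_G(\mathrm{St},I(\omega))=0,\qquad\dim\mathrm{Ext}^1_G(\mathrm{St},\mathbf 1)=1.
$$
The first equality shows that $\mathrm{St}\otimes\chi$ embeds in $\overline\Pi/\chi$. Its preimage in $\overline\Pi$ is a nonsplit extension, and so is isomorphic to $I(\delta)$ by the second. Thus $\overline\Pi$ is an extension of $I(\delta\omega)$ by $I(\delta)$, and Lemma \ref{modp}(a) applies again.
\end{proof}

\begin{Prop}\label{open}
Let $F$ be a totally real field in which every prime dividing $Mp$ splits completely. Suppose that $f_0\in\cS(M,p)$ is irreducible at $p$, and that $L(s,f_{0,F})$ has nonzero central value. Then there is a $t\in\T$ with $x_{f_0}(t)\neq0$ such that, for all $f\in\cS(M,p)$ of any weight $k$,
$$
s_p(f)=s_p(f_0)\ \text{ and }\ x_f(t)\ne0\quad\implies\quad L(k/2,f_F)\ne0.
$$
\end{Prop}

\begin{proof}
We first choose the auxiliary fields, using a theorem of Friedberg and Hoffstein \cite[Theorem B]{FH}. It states that if a quadratic twist of a cuspidal representation of $\PGL_2(\A_F)$ has root number $+1$, then infinitely many quadratic characters with the same components at a given finite set of places give a twist with nonzero central value.

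Applied to the trivial twist, this provides a totally real quadratic extension of $F$, split above $Mp$, over which the central value of $f_0$ is still nonzero. The proposition for that extension implies it for $F$. We may thus assume that $d=[F:\Q]$ is even.

Let $K/F$ be a CM quadratic extension, inert above $Mp$, with character $\eta$. For $\pi$ attached to $f_{0,F}$, the sign $\eta_v(-1)\epsilon(\pi_v)\epsilon(\pi_v\otimes\eta_v)$ is $-1$ at each real place. It is $+1$ at the finite places prime to $Mp$, where $\pi_v$ is unramified, and also at those above $Mp$, by Tunnell's theorem \cite{tunnell}. So $\pi\otimes\eta$ has root number $+1$, and we may choose $K$ so that its central value is nonzero.

Let $B\supset K$ be the quaternion algebra over $F$ ramified exactly at the real places. For $v\mid q\mid Mp$ identify $B_v$ with $M_2(\Q_q)$ so that $K_v^\times$ maps onto $H_q$. Define $U=\prod_{v\nmid p}U_v$ as follows. For $v\mid q\mid M$ it is the preimage of $C_q$ in $\mathrm{GL}_2(\Z_q)$, and elsewhere it is the unit group of a maximal order containing $\co_{K,v}$. For a topological $\Z_p$-module $A$ let $S(A)$ be the space of continuous functions
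$$
B^\times\backslash(B\otimes_F\A_{F,f})^\times/\A_{F,f}^\times U\to A.
$$
It carries commuting actions of $G^d$ and of the semi-local $p$-adic Hecke algebra $\T_B$, topologically generated by the $T_v$ with $v\nmid Mp$. Let $E/\Q_p$ be finite and sufficiently large. We use the following two consequences of Pan's local-global compatibility theorem \cite[\S3.5]{pan}, which needs no hypothesis on the residual representation when $p\ge5$.
\begin{enumerate}
\item For each maximal ideal $\mathfrak m\subset\T_B$ the representation $S(\F_p)[\mathfrak m]\otimes\F$ of $G^d$ has finite length, and its constituents are tensor products of irreducible representations of $G$.
\item Let $y:\T_B\to E$ be a system of eigenvalues whose Galois representation is absolutely irreducible at every $v\mid p$. Then $S(E)[y]\cong(\widehat\bigotimes_{v\mid p}\Pi_v)^{\oplus m}$ for some $m$, with each $\Pi_v$ as in Lemma \ref{banach}.
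\end{enumerate}

Put $s=s_p(f_0)$. Let $S(A)^s$ be the subspace fixed by $H^d$ on which each of the $d$ copies of $c$ acts by $s$, and let $\cN$ be the Pontryagin dual of $S(\Q_p/\Z_p)^s$. By (a), Lemma \ref{modp}(c) and the topological Nakayama lemma, $\cN$ is finitely generated over $\T_B$. For a continuous homomorphism $y:\T_B\to E$, the dual of $\cN\otimes_yE$ is $S(E)^s[y]$. Define $e\in\cN$ by
$$
e(\phi)=\sum_a\phi(a),\qquad a\in K^\times\backslash\A_{K,f}^\times/\A_{F,f}^\times\widehat\co_K^\times.
$$

Let $f\in\cS(M,p)$ have weight $k$ and $s_p(f)=s$. The Jacquet-Langlands transfer of $f_F$ to $B^\times$ defines $y_f:\T_B\to E$, and its prime-to-$p$ part has a unique $U$-fixed line. So the locally $W_k^{\otimes d}$-algebraic vectors of $S(E)[y_f]$ form the irreducible representation $(W_k\otimes\pi_{f,p})^{\otimes d}$. Let $\phi_f\in S(E)^s[y_f]$ span the line $(W_k^H\otimes\pi_{f,p}^H)^{\otimes d}$.

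Up to a nonzero scalar, $e(\phi_f)$ is the period over $K^\times\A_F^\times\backslash\A_K^\times$ of the corresponding classical form. That form is $K_v^\times$-invariant at the places above $Mp\infty$, and at the other places it is a test vector by \cite[Proposition 2.3]{GP}. Waldspurger's formula \cite{wald} therefore gives
\begin{equation}\label{waldspurger}
e(\phi_f)\ne0\iff L(k/2,f_F)\,L(k/2,f_F\otimes\eta)\ne0.
\end{equation}

Apply (b) to $y=y_{f_0}$. The irreducibility of the locally algebraic vectors above forces $m=1$. By Lemma \ref{banach}, $S(E)^s[y_{f_0}]$ is then the line spanned by $\phi_{f_0}$. By (\ref{waldspurger}) and the choice of $K$, it follows that $e$ spans $\cN\otimes_{y_{f_0}}E$.

It remains to pass from $\T_B$ to $\T$. For $v\mid r\nmid Mp$ of residue degree $n$, let $T_v'\in\T$ be the sum of the $n$th powers of the roots of $X^2-T_rX+r$. Then $x_f(T_v')=y_f(T_v)$. Let $R\subset\T_B\times\T$ be the closed subalgebra generated by the pairs $(T_v,T'_v)$. It is compact, so it surjects onto $\T_B$, and $x_f$ and $y_f$ induce the same homomorphism on it.

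The finitely generated $\T$-module $(\cN/Re)\otimes_R\T$ thus has zero fiber at $x_{f_0}$. Hence it is killed by some $t$ with $x_{f_0}(t)\ne0$. If $s_p(f)=s$ and $x_f(t)\ne0$, then $e$ spans $\cN\otimes_{y_f}E$. Since $\phi_f$ is a nonzero linear form on this space, $e(\phi_f)\neq0$. Now apply (\ref{waldspurger}).
\end{proof}

\section{Results in weight two}
\label{sec:two}

In this section $F$ is totally real and satisfies (P). Put $\Delta=\Gal(\tilde F/\Q)$, and call a prime \emph{split} if it splits completely in $F$, or equivalently in $\tilde F$. We will construct a form with nonzero central value over $F$ whose level is divisible only by split primes.

Choose a large split prime $q_0\equiv1\pmod4$. There are about $q_0^2/12$ newforms of weight two and level $q_0^2$, and only about $q_0^2/24$ of them are twists of forms on $\Gamma_1(q_0)$. So one of them, say $g$, is supercuspidal of depth zero at $q_0$. It has no complex multiplication, as every imaginary quadratic field is ramified at a prime other than $q_0$.

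By \cite{serre}, $a_\ell(g)\ne0$ for a set of primes $\ell$ of density one. Choose a large such $\ell$ which splits completely in $\tilde F$ and in the Hecke field of $g$. In particular we require
$$
\ell>2[F:\Q]+3,\qquad \ell\nmid q_0(q_0^2-1)|\Delta|.
$$
All conjugates of $a_\ell(g)$ have absolute value less than $\ell$, so $g$ is ordinary at some prime $\lambda\mid\ell$. Let $V$ be the mod $\lambda$ representation of $g$. Since $\ell$ is large, its image is $\mathrm{GL}_2(\F_\ell)$ by \cite{ribet}. The field $\Q(V)$ is ramified only at $\ell$ and $q_0$, so $\Omega=\tilde F(V)$ has Galois group $\mathrm{GL}_2(\F_\ell)\times\Delta$ over $\Q$. Fix a complex conjugation $\kappa$ and a basis $e_+,e_-$ of $V$ with $\kappa e_\pm=\pm e_\pm$.

\begin{Def}
An \emph{auxiliary prime} is a prime $q$ unramified in $\Omega$, with a choice of decomposition group whose Frobenius element $\varphi_q$ acts on $\Omega$ as $\kappa$.
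\end{Def}

Such a prime is split and satisfies $q\equiv-1\pmod\ell$. In the decomposition
$$
H^1(\Q_q,V)=H^1(\Q_q,\F_\ell e_+)\oplus H^1(\Q_q,\F_\ell e_-)
$$
both summands are isotropic lines for the Tate pairing, which is symmetric. The first is the unramified line, and we call the second the \emph{ramified line}.

For a finite set $Q$ of auxiliary primes and a subfield $F'\subset\tilde F$, define $\Sel_Q(F')\subset H^1(F',V)$ by the following self-dual local conditions. We take the ramified line above $Q$, the finite flat classes above $\ell$, and the unramified classes elsewhere. Note that $H^1(\Q_{q_0},V)=0$, since inertia at $q_0$ acts without fixed vectors through a group of order prime to $\ell$.

\begin{Lem}\label{raise}
For each $Q$ there is a weight two newform $f_Q$ of level $q_0^2\prod_{q\in Q}q^2$, and a prime above $\ell$ of its Hecke field, with the following properties.
\begin{enumerate}
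\item $f_Q$ is supercuspidal of depth zero at each prime dividing its level. It is ordinary at the chosen prime, with residual representation $V$.
\item Let $A$ be the divisible Galois module of $f_Q$ at that prime, with coefficient ring $\co$ and uniformizer $\varpi$. For every $F'\subset\tilde F$ the Bloch-Kato Selmer group satisfies
$$
H^1_f(F',A)[\varpi]\cong\Sel_Q(F')\otimes_{\F_\ell}\co/\varpi.
$$
\end{enumerate}
\end{Lem}

\begin{proof}
At $q\in Q$, the representation $V$ has a lift induced from a character of the unramified quadratic extension of $\Q_q$ which has order $\ell$ on inertia. Diamond and Taylor \cite[Theorem 3]{DT} prove that, for $\ell\ge5$, an irreducible mod $\ell$ representation arising in weight two and level prime to $\ell$ has a modular lift of weight two and level prime to $\ell$ which agrees on inertia, at each prime other than $\ell$, with any prescribed local lift (almost all of these being unramified). We use the lifts just described at $Q$, and those given by $g$ elsewhere. The resulting form has everywhere unramified, hence trivial, character. It is ordinary because $V$ is reducible at $\ell$. This proves (a).

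As $V^{G_{F'}}=0$, part (b) amounts to comparing local conditions. Above $\ell$, the preimage of the Bloch-Kato condition is the flat cohomology of the finite flat model of $V$, which is unique because $\ell$ is odd and unramified. At the other places of good reduction it is the unramified subgroup.

At $q\in Q$ the Bloch-Kato condition is zero. Its preimage is the image of the connecting map on $A^{G_{\Q_q}}/\varpi$, and this is a line because $A^{G_{\Q_q}}$ is finite and $V^{G_{\Q_q}}$ is a line. Let $\tau$ generate tame inertia. In the $\ell$-adic representation, $\varphi_q$ has trace zero and conjugates $\tau$ to $\tau^{-1}$. In a basis of the lattice lifting $e_+,e_-$ we therefore have
$$
\varphi_q=\begin{pmatrix}\alpha&0\\0&-\alpha\end{pmatrix},\qquad
\tau=\begin{pmatrix}a&b\\b'&a\end{pmatrix}.
$$
Here $\alpha^2=-q$ and $\alpha\equiv1\pmod\ell$, while $2a=\zeta+\zeta^{-1}$ for a primitive $\ell$th root of unity $\zeta$. Also $bb'=a^2-1$, and $\varpi$ divides both $b$ and $b'$ because $V$ is unramified at $q$. Thus $\varpi b'$ divides $a-1$, which divides $\ell$, which divides $\alpha-1$. It follows that the element $x=(\varpi b')^{-1}e_+$ of $A$ satisfies $(\varphi_q-1)x=0$ and $(\tau-1)x=\varpi^{-1}e_-$. So $\varpi x$ is invariant, and the connecting map sends it to a nonzero class in the ramified line.
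\end{proof}

Let $\mathcal R$ be the set of irreducible constituents of $\Ind_F^\Q\mathbf 1$; it contains $\mathbf 1$. By (P), each $\rho\in\mathcal R$ is realizable over $\Q$. We may therefore regard it as an absolutely irreducible $\F_\ell[\Delta]$-module with an invariant nondegenerate symmetric form $(\ ,\ )$. For any $\F_\ell[\Delta]$-module $\rho$ put
$$
\Sel_Q(\rho)=(\Sel_Q(\tilde F)\otimes\rho)^\Delta\subset H^1(\Q,V\otimes\rho),\qquad n_Q(\rho)=\dim\Sel_Q(\rho).
$$
As $\ell\nmid|\Delta|$, the function $n_Q$ is additive and $n_Q(\Ind_{F'}^\Q\mathbf 1)=\dim\Sel_Q(F')$. For $\rho\in\mathcal R$ the group $\Sel_Q(\rho)$ is cut out by self-dual local conditions.

\begin{Lem}\label{parity}
For every $Q$ and every $\rho\in\mathcal R$ we have $n_Q(\rho)\equiv n_Q(\mathbf 1)\dim\rho\pmod 2$.
\end{Lem}

\begin{proof}
By (P) it suffices to prove the congruence for $\rho=\Ind_{F'}^\Q\mathbf 1$ with $F'\subset\tilde F$. By Lemma \ref{raise} and the Cassels-Tate pairing \cite{flach}, $\dim\Sel_Q(F')$ has the parity of the corank of $H^1_f(F',A)$. Nekov\'a\v r \cite[Theorem 12.2.3]{nek} proves that this corank has the parity predicted by the root number, for an ordinary Hilbert newform of parallel weight two and trivial character which is not a principal series at some finite place. This applies to $f_{Q,F'}$, which is supercuspidal above $q_0$. Finally, the root number of $f_{Q,F'}$ is the $[F':\Q]$th power of that of $f_Q$, because the real place and all primes in the level split completely in $F'$.
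\end{proof}

For an auxiliary prime $q$, take as basis of the unramified line the class $\varphi_q\mapsto e_+$, and take the dual basis of the ramified line. This gives isomorphisms
$$
(u_q,r_q):H^1(\Q_q,V\otimes\rho)\cong\rho\oplus\rho,
$$
under which the Tate pairing of $\xi$ and $\xi'$ is $(u_q\xi,r_q\xi')+(u_q\xi',r_q\xi)$. The unramified condition is $r_q=0$ and the ramified condition is $u_q=0$. For $q\notin Q$, let $\Sel_Q^q(\rho)$ be the group obtained by imposing no condition at $q$. Poitou-Tate duality gives
\begin{equation}\label{PT}
r_q(\Sel_Q^q(\rho))=u_q(\Sel_Q(\rho))^\perp.
\end{equation}

\begin{Lem}\label{cheb}
For each $\rho\in\mathcal R$ let $X_\rho\subset H^1(\Q,V\otimes\rho)$ be a finite dimensional subspace and $\mu_\rho:X_\rho\to\rho$ a linear map. There are infinitely many auxiliary primes $q$ such that, for all $\rho$, we have $r_q=0$ and $u_q=\mu_\rho$ on $X_\rho$.
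\end{Lem}

\begin{proof}
The central element $-1\in\mathrm{GL}_2(\F_\ell)$ shows that $H^1(\Omega/\Q,V\otimes\rho)=0$, so $X_\rho$ injects into $\mathrm{Hom}(G_\Omega,V\otimes\rho)$. The modules $V\otimes\rho$ are absolutely irreducible and pairwise nonisomorphic. Hence the evaluation map $G_\Omega\to\bigoplus_\rho\mathrm{Hom}(X_\rho,V\otimes\rho)$ is surjective. Choose $h\in G_\Omega$ mapping to $(e_+\otimes\mu_\rho)_\rho$. For a cocycle $\xi$ we have $(1+\kappa)\xi(\kappa)=0$, so the $e_+$-component of $\xi(h\kappa)$ is $\mu_\rho(\xi)$. By Chebotarev's theorem there are infinitely many $q$ with Frobenius $h\kappa$ in the finite extension of $\Omega$ cut out by the $X_\rho$.
\end{proof}

Lemma \ref{cheb} gives no control over the value of $u_q$ on classes which are ramified at $q$ itself. This matters when $\dim\rho>1$. We get around it by adding two primes at once and using the pigeonhole principle; Khare, Larsen and Ramakrishna \cite{KLR} use pairs of primes for a similar purpose.

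\begin{Prop}\label{kill}
There is a $Q$ such that $\Sel_Q(\rho)=0$ for all $\rho\in\mathcal R$.
\end{Prop}

\begin{proof}
Given $Q$, choose $q$ so that $u_q:\Sel_Q(\rho)\to\rho$ has maximal rank for every $\rho$. If it is surjective, then $n_{Q\cup\{q\}}(\rho)=n_Q(\rho)-\dim\rho$ by (\ref{PT}). If it is injective, then $r_q$ embeds $\Sel_{Q\cup\{q\}}(\rho)$ in $\rho$. Repeating this step, we reach a set $Q$ with $n_Q(\rho)\le\dim\rho$ for all $\rho$. After at most one more step we also have $n_Q(\mathbf 1)=0$. By Lemma \ref{parity} every $n_Q(\rho)$ is now even.

We make the following choices for all $\rho\in\mathcal R$ simultaneously, and omit $\rho$ from the notation. Write $\Sel_Q(\rho)=X_1\oplus X_2$ with $\dim X_1=\dim X_2$. Choose a subspace $Y\subset\rho$ of that dimension, and put $Z=Y^\perp$. Let $\mu_i:\Sel_Q(\rho)\to\rho$ map $X_i$ isomorphically to $Y$ and kill the other summand. Fix a linear map $j:Z\to\rho$ such that the form $J(z,z')=(jz,z')$ is nondegenerate on $Z$.

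Suppose that $q\notin Q$ and that $u_q$ restricts to $\mu_1$ or $\mu_2$. By (\ref{PT}) we may fix a linear map $\xi_q:Z\to\Sel^q_Q(\rho)$ with $r_q\xi_q(z)=z$. Put
$$
\beta_q(z,z')=(u_q\xi_q(z),z')\qquad(z,z'\in Z).
$$
There are infinitely many $q$ for which $u_q$ restricts to $\mu_1$, and finitely many possibilities for the forms $\beta_q$. So we can find distinct such primes $q_y$, indexed by $y\in\F_\ell$, with $\beta_{q_y}=\beta$ independent of $y$. The sum $\Sel_Q(\rho)+\sum_y\xi_{q_y}(Z)$ is direct, as one sees by applying the maps $r_{q_y}$. By Lemma \ref{cheb} there is a further auxiliary prime $q'$ such that
$$
u_{q'}=\mu_2\ \text{ on }\Sel_Q(\rho),\qquad u_{q'}\circ\xi_{q_y}=yj\ \text{ for all }y\in\F_\ell.
$$
Global reciprocity for the classes $\xi_{q_y}(z)$ and $\xi_{q'}(z')$ gives $(u_{q_y}\xi_{q'}(z'),z)=-yJ(z,z')$.

Now let $\xi\in\Sel_{Q\cup\{q_y,q'\}}(\rho)$. Reciprocity against $X_1$ and $X_2$ shows that $z_1=r_{q_y}\xi$ and $z_2=r_{q'}\xi$ lie in $Z$. Hence $\xi=\xi_0+\xi_{q_y}(z_1)+\xi_{q'}(z_2)$ with $\xi_0\in\Sel_Q(\rho)$. Pair the equations $u_{q_y}\xi=0$ and $u_{q'}\xi=0$ with $Z$. The class $\xi_0$ contributes nothing, so $(z_1,z_2)$ lies in the left kernel of the bilinear form on $Z\oplus Z$ with matrix
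$$
\begin{pmatrix}\beta&yJ\\-yJ^{t}&\beta_{q'}\end{pmatrix}.
$$
Its determinant is a polynomial in $y$ of degree exactly $2\dim Z$. These degrees, summed over $\rho\in\mathcal R$, total at most $2[F:\Q]<\ell$. So some $y\in\F_\ell$ makes all of the forms nondegenerate. For this $y$ we get $z_1=z_2=0$. Then $\mu_1\xi_0=\mu_2\xi_0=0$, so $\xi=0$.
\end{proof}

\begin{Cor}\label{seed}
There are a squarefree product $M$ of split primes $\ge5$ and a form $f\in\cS(M)$ of weight two, irreducible at every prime dividing $M$, such that $L(1,f)L(1,f_F)\neq0$.
\end{Cor}

\begin{proof}
Take $f=f_Q$ with $Q$ as in Proposition \ref{kill}. Every cuspidal representation of $\PGL_2(\F_q)$ has a nonzero vector fixed by the nonsplit torus, so $f\in\cS(M)$ for $M=q_0\prod_{q\in Q}q$. By Lemma \ref{raise}, $H^1_f(\Q,A)=H^1_f(F,A)=0$.

We now apply Wan's theorem \cite[Theorem 7]{wan}. Consider a Hilbert newform of parallel weight two and trivial character, over a totally real field unramified at $\ell\ge5$. Suppose that it is good ordinary above $\ell$ and is not a principal series at some finite place. Suppose also that its residual representation is irreducible, with distinct local characters at each place above $\ell$. The theorem asserts that if the central value vanishes, then the Selmer group is infinite. These hypotheses hold for $f$ and for $f_F$, the local characters being distinct on inertia because $\ell$ is split. Hence both central values are nonzero.
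\end{proof}

\section{Results in level one}
\label{sec:one}

\begin{Lem}\label{descend}
Suppose that $F$ is totally real and satisfies {\rm (P)}. There is a $\gamma>0$ such that, for all large $k$ divisible by $4$, at least $\gamma k$ eigenforms of level one and weight $k$ have $L(k/2,f_F)\ne0$.
\end{Lem}

\begin{proof}
Call $f$ \emph{good} if both $L(s,f)$ and $L(s,f_F)$ have nonzero central value. Suppose that $M>1$ is a squarefree product of split primes $\ge5$, and that $\cS(M)$ contains a good form $f_0$ which is irreducible at every prime dividing $M$. Choose $p\mid M$, and let $\T$ be the $p$-adic Hecke algebra attached to $M/p$.

Apply Proposition \ref{open} to $f_0\in\cS(M/p,p)$, once for $F$ and once for $\Q$, and let $t\in\T$ be the product of the two resulting elements. By Lemma \ref{count} we have $\nu(t\T)<\nu(0)$, and the number of $f\in\cS(M/p)$ of weight $k$ with $x_f(t)\ne0$ is $(\nu(0)-\nu(t\T))k+O(1)$. By (\ref{sign}), all of these forms are good when $k$ lies in the appropriate class modulo $4$. By Lemma \ref{hida}, for large $k$ one of them is irreducible at every prime dividing $M/p$.

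Starting from Corollary \ref{seed}, we may therefore remove the primes of $M$ one by one. The last step yields at least $\gamma k$ good forms of level one for all large $k$ in some class modulo $4$. This class is $0$, because $L(k/2,f)=0$ when $f$ has level one and $k\equiv2\pmod4$.
\end{proof}

Let $p\ge5$ split completely in $F$, and from now on take $M=1$. Let $I_p\subset\T$ be the ideal generated by the elements $t$ of Proposition \ref{open}, as $f_0$ runs over all forms satisfying its hypotheses with $s_p(f_0)=-1$. For $f\in\cS(1,p)$ of weight $k$ with $s_p(f)=-1$ we then have
\begin{equation}\label{criterion}
x_f(I_p)\ne0\implies L(k/2,f_F)\ne0,
\end{equation}
and the converse holds if $f$ is irreducible at $p$. By (\ref{sign}) and Lemmas \ref{hida} and \ref{count},
\begin{equation}\label{density}
b_F(k)=\nu(I_p)k+O(1)\qquad(4\mid k).
\end{equation}
The left hand side does not involve $p$, so $\nu_F=\nu(I_p)$ is independent of $p$.

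\begin{Thm}\label{main}
Let $F$ be a totally real field satisfying {\rm (P)}, and let $k$ run over the multiples of $4$.
\begin{enumerate}
\item We have $b_F(k)=\nu_Fk+O(1)$, where $0\le\nu_F<1/12$ and $w(F)\nu_F\in\Z$.
\item If $w(F)=24$ then $b_F(k)$ is bounded.
\end{enumerate}
\end{Thm}

\begin{proof}
Lemma \ref{descend} gives $\nu_F<1/12$. By the definition of $\nu(I_p)$, we have $(p^3-p)\nu_F\in\Z$ for every split $p\ge5$. The greatest common divisor of these numbers $p^3-p$ is $w(F)$. Indeed, it could differ from $w(F)$ only at a split prime $r\geq 5$. Such an $r$ is unramified in $\tilde F$, so there are split primes $p\equiv2\pmod r$, and $r$ divides neither number. This proves (a).

Suppose that $w(F)=24$. Then $\tilde F\cap\Q(\mu_8)=\Q$, so there is a split prime $p>5$ with $p\equiv5\pmod8$. Let $\chi$ be the character of $\Q(\sqrt p)$, and put $F'=F(\sqrt p)$. Then
\begin{equation}\label{factor}
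L(s,f_{F'})=L(s,f_F)\,L(s,(f\otimes\chi)_F),
\end{equation}
so it suffices to prove that $\nu_{F'}=0$.

The field $F'$ satisfies (P), because its constituents are the $\rho$ and $\rho\otimes\chi$ with $\rho\in\mathcal R$. We also have $w(F')=24$. Indeed, a subfield of $\tilde F(\sqrt p)$ which is unramified at $p$ lies in $\tilde F$, and $\Q(\cos(2\pi/p))$ has ramification degree greater than $2$ at $p$. By (a), $\nu_{F'}$ is either $0$ or $1/24$.

To exclude the second value we work at $p$. Since $-1$ is a square modulo $p$, the group $\PGL_2(\Z)$ lies in the index two subgroup $G_0'\subset G_0$ of elements with square determinant. The two cosets of $G_0'$ give a decomposition $\bM=\bM^0\oplus\bM^1$ of $G_0'$-modules, whose summands are interchanged by $G_0\smallsetminus G_0'$. The operator $T_r$ preserves or interchanges them according as $\chi(r)$ is $1$ or $-1$. Conjugation by the involution $(1,-1)$ of $\bM$ thus defines an automorphism $\iota$ of $\T$, with $x_{f\otimes\chi}=x_f\circ\iota$ for $f$ of level one.

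The ideal $I'=I_p\cdot\iota(I_p)$ is stable under $\iota$, so $\bM/I'\bM$ inherits the decomposition. Its two summands have equal rank, because $G_1$ is normal in $G_0$. Hence
$$
\nu(I')\in\frac{2}{p^3-p}\,\Z.
$$
If $f$ has level one and weight divisible by $4$, then $f\otimes\chi\in\cS(1,p)$, and $s_p(f\otimes\chi)=-1$ by (\ref{sign}). Suppose that $f$ is irreducible at $p$. By (\ref{factor}), together with (\ref{criterion}) and its converse, $L(k/2,f_{F'})\ne0$ if and only if $x_f(I')\ne0$. Lemmas \ref{hida} and \ref{count} now give $\nu_{F'}=\nu(I')$. As $p^3-p\equiv8\pmod{16}$, the denominator of $\nu_{F'}$ is not divisible by $8$. Therefore $\nu_{F'}=0$.
\end{proof}

\begin{Cor}\label{artin}
Let $F/\Q$ be a totally real Galois extension with group $S_n$, containing neither $\sqrt2$ nor $\sqrt5$. In each weight $k$ divisible by $4$, all but a bounded number of level one eigenforms $f$ have the following property: for every representation $\rho$ of $\Gal(F/\Q)$, the function $L(s,f\otimes\rho)$ is holomorphic and nonzero at $s=k/2$.
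\end{Cor}

\begin{proof}
The maximal abelian subfield of $F$ is at most quadratic, so Theorem \ref{main}(b) applies to every subfield $F'\subset F$. Every character of $S_n$ is an integral combination of permutation characters. Hence $L(s,f\otimes\rho)$ is a product of integral powers of the functions $L(s,f_{F'})$.
\end{proof}

The ideal $I_p$ also controls forms which are ramified at $p$, so Theorem \ref{main} has a consequence in weight two. Recall that the number of weight two newforms of level $p^{2n}$ and root number $+1$ has order of magnitude $p^{2n}$ as $n\to\infty$.

\begin{Cor}\label{depth}
Let $F$ be as in Theorem \ref{main}(b), and let $p\ge5$ split completely in $F$. As $n\to\infty$, all but $O(p^n)$ of the weight two newforms of level $p^{2n}$ and root number $+1$ satisfy $L(1,f_F)\ne0$.
\end{Cor}

\begin{proof}
Let $f$ be such a form. Its conductor exponent is even, so $\pi_{f,p}^H\ne0$ by \cite{tunnell}. By \cite[Theorem 4]{prasad}, $c$ acts on this line by the local root number, which is $-1$. Thus $s_p(f)=-1$, and if $L(1,f_F)=0$ then $x_f(I_p)=0$ by (\ref{criterion}).

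Since $\nu(I_p)=0$, the module $\bM/I_p\bM$ is torsion. Its $G_n$-coinvariants therefore have dimension $O(p^{2n})$, by a theorem of Harris \cite{harris}. By (\ref{control}), each $f$ with $x_f(I_p)=0$ contributes $\dim\pi_{f,p}^{G_n}$ to this dimension. The representation $\pi_{f,p}^{G_n}$ of $G_0/G_n$ is nonzero and has no $G_{n-1}$-fixed vector, so its dimension is $\gg p^n$.
\end{proof}

\end{document}
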